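\documentclass[12pt]{amsart}
\usepackage{amsthm,amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}

\newcommand{\girth}{\operatorname{girth}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title[The compression threshold for exactness]{The sharp compression threshold for exactness of discrete groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a finitely generated group which is not exact, although it acts on a CAT(0) cube complex with orbits which are undistorted in the edge metric. The group embeds bi-Lipschitzly in $\ell^1$ and has Hilbert space compression $1/2$, so the exactness criterion of Guentner and Kaminker is sharp. We also show that their criterion holds, with the same exponent, when Hilbert space is replaced by a Hadamard manifold or by a CAT(0) cube complex with its geodesic metric, in either case of possibly infinite dimension. Finally we determine, for each $1\le p<\infty$, exactly which $L^p$ compression functions force a group to be exact.
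\end{abstract}
\maketitle

\section*{Introduction}

A discrete group $G$ is called exact when the minimal tensor product with $C^*_r(G)$ carries short exact sequences of $C^*$-algebras to short exact sequences. For a finitely generated group this is a condition on the word metric: it is equivalent to Yu's property A \cite{HR,Oz}, and so it implies that $G$ embeds uniformly in Hilbert space. In the other direction, a sufficiently good embedding implies exactness.

\begin{thm*}[Guentner, Kaminker \cite{GK}]
A finitely generated group whose Hilbert space compression exceeds $1/2$ is exact.
\end{thm*}

The exponent $1/2$ is just what a cube complex supplies, since its hyperplanes give an embedding in Hilbert space which replaces the edge metric by its square root. Campbell and Niblo \cite{CN} improved this embedding in finite dimensions, and thereby proved exactness for co-compactly cubulated groups; see also \cite{BCGNW}. In infinite dimensions the exponent cannot always be improved, as Thompson's group $F$ shows \cite{AGuS}. It is therefore natural to ask whether the square root was already enough. Osajda \cite{Os} constructed non-exact groups acting properly on CAT(0) cube complexes, but his theorem gives no power lower bound for the compression.

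Our first result shows that the square root is not enough.

\begin{thm*}[Theorem A]
There is a finitely generated non-exact group $G$ acting on a CAT(0) cube complex so that the orbit map of a vertex is bi-Lipschitz for the edge metric. In particular $G$ embeds bi-Lipschitzly in $\ell^1$, and its Hilbert space compression is $1/2$.
\end{thm*}

Taking direct products with the groups of prescribed compression in \cite{ADS}, we see that the Hilbert space compressions of finitely generated non-exact groups fill out exactly the interval $[0,1/2]$.

An infinite dimensional cube complex also carries a geodesic CAT(0) metric, which need not be quasi-isometric to the edge metric. For this metric the answer is the opposite one.

\begin{thm*}[Theorem B]
Let $Y$ be either a CAT(0) cube complex of arbitrary dimension with its geodesic metric, or a complete CAT(0) space whose tangent cones embed in Hilbert space with uniformly bounded distortion. A finitely generated group admitting a Lipschitz map to $Y$ of asymptotic compression greater than $1/2$ is exact.
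\end{thm*}

By Theorem A the exponent is sharp for both classes of spaces. For Lebesgue spaces we can locate the threshold up to a multiplicative constant.

\begin{thm*}[Theorem C]
Let $1\le p<\infty$, put $q=\min\{p,2\}$, and let $\rho:[1,\infty)\to[0,\infty)$ be non-decreasing. The following are equivalent.
\begin{enumerate}
\item Every finitely generated group admitting a Lipschitz map to $L^p$ with compression function at least $\rho$ is exact.
\item The ratio $\rho(r)/r^{1/q}$ is unbounded.
\end{enumerate}
\end{thm*}

The construction in Theorem A owes a good deal to earlier work. Walls in mod $2$ homology covers were used by Arzhantseva, Guentner and \v Spakula \cite{AGS} to separate property A from embeddability for spaces of bounded geometry. Ostrovskii \cite{Ost} showed that suitable covers of this kind embed bi-Lipschitzly in $\ell^1$, which gives the counterpart of Theorem A for metric spaces. The use of such graphs as small cancellation relators is due to Arzhantseva and Osajda \cite{AO} and Osajda \cite{Os}. The first of these papers obtains a linear bound for the wall metric under a lacunarity hypothesis. The second obtains non-exact groups under a hypothesis which yields properness. We follow their scheme, using Osajda's labelling theorem. To obtain both conclusions together we take two levels of one congruence tower: a shallow level carries the labels and a very deep level carries the walls.

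Theorem B needs a different method from that of \cite{GK}, since we have no kernel of negative type to work with. We find almost invariant functions by minimising the sum of a Dirichlet energy and a bounded function of the entropy. A minimiser satisfies a Poincar\'e inequality, and the geometry of $Y$ then bounds its entropy.

The sections are arranged as follows. Section \ref{cubes} contains the definitions and the one property of CAT(0) spaces that we need. In section \ref{graphs} we construct the group $G$. In section \ref{walls} we define its walls and describe how a geodesic can cross a wall twice, and in section \ref{compression} we deduce that the wall metric is bi-Lipschitz to the word metric. The three theorems are proved in section \ref{exact}.

Theorem B assumes no bound on dimension, no local compactness and no lower curvature bound. Besides cube complexes it covers all Hadamard manifolds, including those modelled on Hilbert space, and the Hilbert--Hadamard spaces of \cite{GWY}. Our results do not decide whether Thompson's group $F$ is exact, but Theorem A shows that an undistorted cubical action cannot by itself settle that question.

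\section{CAT(0) cube complexes}\label{cubes}

We refer to \cite{BH} for CAT(0) geometry and to the appendices of \cite{Le} for infinite dimensional cube complexes. The edge metric $d_1$ on the vertices of a CAT(0) cube complex counts separating hyperplanes. The geodesic metric $d_2$ is the path metric obtained from the Euclidean metrics on the cubes. Assigning one coordinate to each hyperplane gives a map to Hilbert space which is isometric on each cube, so $\sqrt{d_1}\le d_2\le d_1$ on vertices. Every finite set of points lies in a finite convex subcomplex.

A \emph{wall} in a set is a partition into two non-empty parts. Suppose that a group acts on a set and preserves a family of walls, and that the number $\delta(x,y)$ of walls separating any two points is finite. Then the group acts on a CAT(0) cube complex, and there is an equivariant map from the set to the vertices under which $d_1$ pulls back to $\delta$ \cite{ChN,Ni}.

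\begin{defi}
Let $G$ be a finitely generated group with word metric $d$, and let $f:G\to Y$ be a Lipschitz map to a metric space. Its \emph{compression function} and \emph{asymptotic compression} are
\[
\rho_f(r)=\inf_{d(x,y)\ge r}d_Y(f(x),f(y)),\qquad
\liminf_{r\to\infty}\frac{\log\max\{\rho_f(r),1\}}{\log r}.
\]
The \emph{Hilbert space compression} of $G$ is the supremum of the asymptotic compressions of its Lipschitz maps to Hilbert space.
\end{defi}

On a finitely generated group every large scale Lipschitz map is Lipschitz, so this agrees with the definition in \cite{GK}.

\begin{defi}
A metric space $Y$ \emph{embeds in Hilbert space on average} if there is a constant $\kappa$ such that, for every finite $Z\subset Y$ and every probability measure $\mu$ on $Z$, some $1$-Lipschitz map $\phi$ from $Z$ to Hilbert space satisfies
\[
\sum_{x,y}\mu(x)\mu(y)\,d_Y(x,y)^2\le\kappa\sum_{x,y}\mu(x)\mu(y)\,\|\phi(x)-\phi(y)\|^2 .
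\]
\end{defi}

The next lemma is known. The barycentre argument comes from Wang \cite{Wa} and Izeki and Nayatani \cite{IN}, and the case of cube complexes from Fujiwara and Toyoda \cite{FT}.

\begin{lemma}\label{average}
Every space $Y$ as in Theorem B embeds in Hilbert space on average.
\end{lemma}

\begin{proof}
Suppose first that $Y$ is complete and that its tangent cones embed with distortion at most $K$. Let $b$ minimise $\sum_x\mu(x)d_Y(b,x)^2$ and write $|x|=d_Y(b,x)$. The logarithm map from $Y$ to the tangent cone $T$ at $b$ is $1$-Lipschitz, and
\[
d_T(\log x,\log y)^2=|x|^2+|y|^2-2|x||y|\cos\angle_b(x,y).
\]
For $y\neq b$, the first variation formula along $[b,y]$ gives $\sum_x\mu(x)|x|\cos\angle_b(x,y)\le0$. Hence
\[
\sum_{x,y}\mu(x)\mu(y)\,d_T(\log x,\log y)^2\ge2\sum_x\mu(x)|x|^2
\ge\frac12\sum_{x,y}\mu(x)\mu(y)\,d_Y(x,y)^2 .
\]
Composing with an embedding of $T$, we may take $\kappa=2K^2$.

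If $Y$ is a cube complex we pass to a finite convex subcomplex containing $Z$. Its tangent cones have the form $\mathbb R^k\times O$, where $O$ consists of the vectors in $[0,\infty)^I$ whose supports are simplices of a simplicial complex on $I$. The inclusion $O\to\mathbb R^I$ is $1$-Lipschitz for the path metric. Given $u,v\in O$, let $w$ be their coordinatewise minimum. The segments $[u,w]$ and $[w,v]$ lie in $O$ and are orthogonal, so their total length is at most $\sqrt2\,\|u-v\|$. Thus we may take $K=\sqrt2$.
\end{proof}

\section{Labelled graphs and their covers}\label{graphs}

For $m\ge3$ let $\Delta_m$ be the Cayley graph of $SL_2(\mathbb Z/3^m)$ with respect to
\[
\begin{pmatrix}1&2\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\2&1\end{pmatrix}.
\]
These matrices freely generate a subgroup of finite index in $SL_2(\mathbb Z)$. A word of length $\ell$ in them has entries of absolute value at most $3^\ell$, so $\Delta_m$ is a connected $4$-regular graph of girth at least $m$. By Selberg's theorem these graphs are expanders \cite[Chapter 4]{Lu}, so their diameters are $O(m)$. Fix $A\ge1$ with
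\[
\diam\Delta_m\le A\girth\Delta_m\qquad\text{for all }m.
\]
For $m'>m$ the natural map $\Delta_{m'}\to\Delta_m$ is a regular covering.

Let $B$ be one of these graphs, with girth $g$, and let $R\to B$ be the covering corresponding to the kernel of $\pi_1(B)\to H_1(B;\mathbb Z/2)$. A closed path in $B$ lifts to a closed path precisely when it uses every edge an even number of times. By a \emph{fibre} of $R$ we mean the set of all edges lying over one edge of $B$. Distances between edges are measured between nearest endpoints. The second part of the following lemma is Ostrovskii's observation \cite{Ost}.

\begin{lemma}\label{cover}
\begin{enumerate}
\item Distinct edges of a fibre are at distance at least $g-1$.
\item A geodesic $\sigma$ in $R$ crosses at least $|\sigma|/(2A+1)$ fibres an odd number of times.
\end{enumerate}
\end{lemma}

\begin{proof}
Distinct lifts of an edge $e$ are disjoint. A shortest path between two of them projects to a non-trivial path without backtracking which begins and ends on $e$ and is not $e$ itself. Its union with $e$ contains a cycle, which gives (1).

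For (2), let the projection of $\sigma$ run from $u$ to $v$, and let $z$ be the set of edges it uses an odd number of times. In the subgraph formed by $z$ all degrees are even, except at $u$ and $v$ when these are distinct. In that case one component has an Euler path from $u$ to $v$. Each remaining component has an Euler circuit, and so has at least $g$ edges.

For each such circuit, travel to it from $u$ along a path of length at most $Ag$, go round it, and return along the same path. Then follow the Euler path, if there is one. The resulting path has length at most $|z|+2Ag\cdot|z|/g$, and the edges it uses an odd number of times are exactly those of $z$. It therefore lifts to a path with the same endpoints as $\sigma$, and $|\sigma|\le(2A+1)|z|$.
\end{proof}

A \emph{labelling} of a graph by a set $S$ gives each edge an orientation and a letter from $S$, so that paths spell words in $S^{\pm1}$. It is \emph{reduced} if paths without backtracking spell reduced words. We use the following result, with small cancellation constant $1/6$.

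\begin{thm*}[Osajda {\cite[Theorem 1]{Os}}]
Let $\Theta_n$ be finite connected graphs of bounded degree, with $\diam\Theta_n\le A\girth\Theta_n$ and
\[
1<\lfloor\tfrac16\girth\Theta_n\rfloor<\lfloor\tfrac16\girth\Theta_{n+1}\rfloor .
\]
Then $\bigsqcup\Theta_n$ has a reduced labelling by a finite set $S$ such that a path without backtracking in $\Theta_n$, of length at least $\frac16\girth\Theta_n$, spells a word which is spelt by no other path in $\bigsqcup\Theta_n$.
\end{thm*}

Apply this to a subsequence $\Theta_n$ of the graphs $\Delta_m$, and put $p_n=\lceil\frac16\girth\Theta_n\rceil$. Next choose $B_n$, again among the $\Delta_m$, so that it covers $\Theta_n$ and its girth $g_n$ satisfies
\begin{equation}\label{deep}
g_n\ge(8A+4)\,4^{5p_n+3}.
\end{equation}
In particular
\begin{equation}\label{easy}
g_n>24p_n,\qquad g_n-1-5p_n\ge g_n/2>p_n .
\end{equation}
Let $R_n$ be the mod $2$ homology cover of $B_n$, with the labelling lifted from $\Theta_n$. Since $\pi_1(R_n)$ is characteristic in $\pi_1(B_n)$, which is normal in $\pi_1(\Theta_n)$, the covering $R_n\to\Theta_n$ is regular. Its deck transformations permute the fibres of $R_n\to B_n$.

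\begin{defi}
Let $G$ be the group with generating set $S$ whose relations are the words spelt by closed paths in the graphs $R_n$. Let $X$ be its Cayley graph, with path metric $d$. A \emph{relator} is the image of a label preserving map $R_n\to X$.
\end{defi}

Following \cite{Gr}, a \emph{piece} is a path without backtracking whose word is spelt by two paths in $\bigsqcup R_n$ that are not related by a label preserving automorphism. Suppose that a path without backtracking of length $p_n$ in $R_n$ spells the same word as a path in $R_m$. Their projections to $\bigsqcup\Theta_n$ coincide, so $m=n$ and they differ by a deck transformation. Hence pieces in $R_n$ are shorter than $p_n$. As $\girth R_n\ge g_n>24p_n$, the presentation satisfies the graphical small cancellation condition $Gr'(1/24)$.

We need two standard consequences of this condition. They are proved, already for $Gr'(1/6)$, in \cite{Gr,GS}.

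\begin{lemma}\label{standard}
\begin{enumerate}
\item Each label preserving map $R_n\to X$ is an isometric embedding. Its image is convex, that is, it contains every geodesic of $X$ joining two of its vertices.
\item Every simple closed path in $X$ bounds a disc diagram in which the boundary of each face maps bijectively to a simple cycle in a relator, and each interior arc is a piece.
\end{enumerate}
\end{lemma}

Here an \emph{arc} is a maximal path whose inner vertices have degree $2$ in the diagram.

If the images of two label preserving maps $R_n\to X$ and $R_m\to X$ share a path of length $p_n$ without backtracking, then the argument above shows that $m=n$ and that the maps differ by a deck transformation. So every relator $R$ has well defined fibres and well defined constants $p(R)=p_n$ and $g(R)=g_n$. We also obtain:

\begin{lemma}\label{overlap}
A geodesic contained in two distinct relators $R$ and $R'$ has length less than $\min\{p(R),p(R')\}$.\qed
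\end{lemma}

\section{Geodesics and walls}\label{walls}

By convexity, a geodesic which meets a relator $R$ does so in a subpath. We say that it \emph{enters} $R$ at the first vertex of this subpath.

\begin{lemma}\label{entry}
If two geodesics starting at the same vertex enter a relator $R$ at $x$ and $x'$, then $d(x,x')\le4p(R)$.
\end{lemma}

\begin{proof}
Assume that $x\ne x'$. Cut the geodesics off at $x$ and $x'$, and discard the parts before their last common vertex. Join $x$ to $x'$ by a geodesic $\sigma$ in $R$. This gives a simple geodesic triangle in which the two sides other than $\sigma$ contain no edge of $R$. Fill it with a diagram as in Lemma \ref{standard}. If there is only one face then it lies in a relator other than $R$, and Lemma \ref{overlap} gives $|\sigma|<p(R)$.

Suppose then that there are at least two faces. For a face $\Pi$ let $e(\Pi)$ and $i(\Pi)$ be the numbers of its exterior and interior arcs, and put
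\[
k(\Pi)=6-2e(\Pi)-i(\Pi).
\]
After erasing the vertices of degree $2$ we have $3V\le2E$ and $V-E+F=1$, so
\[
\sum_\Pi k(\Pi)=6F-2E\ge6 .
\]
We use three observations.
\begin{itemize}
\item In the boundary of $\Pi$ each exterior arc is followed by an interior arc. Hence $k(\Pi)\le6-3e(\Pi)$.
\item At most half of the edges of $\partial\Pi$ lie on any one side of the triangle. Indeed the side is geodesic, and any two vertices of $\partial\Pi$ are within $|\partial\Pi|/2$ of one another.
\item Each interior arc of $\Pi$ is shorter than $|\partial\Pi|/24$. So if the exterior edges of $\Pi$, should there be any, all lie on one side, then $i(\Pi)\ge13$ and $k(\Pi)\le-7$.
\end{itemize}

Call $\Pi$ a \emph{corner face} if a corner of the triangle is an inner vertex of one of its exterior arcs. There are at most three corner faces, and each has $k\le3$. For any other face each exterior arc lies in a single side. Such a face has $k\le-7$ if $e\le1$, has $k\le0$ if $e=2$, and has $k\le-3$ if $e\ge3$. Since the sum is at least $6$, every face has $k\ge-3$, and all but at most one of the non-corner faces have $e=2$.

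No face lies in $R$, for its exterior edges would all be on $\sigma$, giving $k\le-7$. So each face $\Pi$ lies in a relator $R'\ne R$. Its edges on $\sigma$ belong to the subpath $\sigma\cap R'$, and by Lemma \ref{overlap} there are fewer than $\min\{p(R),|\partial\Pi|/24\}$ of them.

A non-corner face with $e=2$ has $i\le5$. If one of its exterior arcs lay on $\sigma$ we would have $|\partial\Pi|<(\frac12+\frac6{24})|\partial\Pi|$, which is impossible. Thus at most four faces have edges on $\sigma$, and $|\sigma|\le4p(R)$.
\end{proof}

Now consider the equivalence relation on the edges of $X$ generated by declaring two edges equivalent when they lie in the same fibre of some relator. An equivalence class $W$ meets each relator in a union of fibres, so every closed path in a relator crosses $W$ an even number of times. These paths normally generate $\pi_1(X)$, so the same is true of every closed path in $X$.

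Hence $W$ determines a wall in $G$: two vertices are separated when the paths between them cross $W$ an odd number of times. The wall determines $W$, and we use the same name for both. The family of walls is $G$-invariant. Since each edge belongs to just one wall, $\delta\le d$.

\begin{defi}
Let $\gamma$ be a geodesic in $X$. A relator $R$ is \emph{long} if $|\gamma\cap R|\ge g(R)/2$. A fibre of a long relator $R$ is \emph{exposed} if it contains an edge within distance $5p(R)$ of an endpoint of $\gamma\cap R$.
\end{defi}

\begin{lemma}\label{twice}
Let $e$ and $e'$ be distinct edges of a geodesic $\gamma$ which belong to the same wall. Then $e$ lies in a long relator in which its fibre either contains $e'$ or is exposed.
\end{lemma}

\begin{proof}
Choose a shortest sequence of edges $e=e_0,e_1,\ldots,e_k=e'$ such that $e_{j-1}$ and $e_j$ lie in the same fibre of a relator $Q_j$. Consecutive edges are distinct, and so are consecutive relators. By Lemma \ref{cover},
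\[
d(e_{j-1},e_j)\ge g(Q_j)-1 .
\]
If $k=1$ then $Q_1$ is long by convexity, and we are done. Suppose that $k\ge2$ and let $y$ be an endpoint of $e'$.

\textbf{Claim:} Every geodesic from $y$ to a vertex of $Q_j$ enters $Q_j$ within distance $5p(Q_j)$ of $e_j$. Moreover $y\notin Q_j$ when $j<k$.

For $j=k$ this is clear, since $y\in Q_k$. Assume it for $j+1$, and let $\eta$ be a geodesic from $y$ to an endpoint of $e_j$. Both $\eta\cap Q_j$ and $\eta\cap Q_{j+1}$ are terminal segments of $\eta$. By the inductive hypothesis and \eqref{easy},
\[
|\eta\cap Q_{j+1}|\ge g(Q_{j+1})-1-5p(Q_{j+1})>p(Q_{j+1}).
\]
By Lemma \ref{overlap} this segment is not contained in $Q_j$. So $y\notin Q_j$, and $\eta\cap Q_j$ is the shorter of the two segments. It therefore lies in both relators and has length less than $p(Q_j)$. Thus $\eta$ enters $Q_j$ within $p(Q_j)$ of $e_j$, and Lemma \ref{entry} gives the claim for all other geodesics from $y$.

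Apply the claim, with $j=1$, to the part of $\gamma$ running from $y$ to $e$. As $y\notin Q_1$, it enters $Q_1$ at an endpoint $u$ of $\gamma\cap Q_1$, and $d(u,e_1)\le5p(Q_1)$. Consequently
\[
|\gamma\cap Q_1|\ge d(e,u)\ge g(Q_1)-1-5p(Q_1)\ge g(Q_1)/2 .
\]
So $Q_1$ is long, and its fibre containing $e$ and $e_1$ is exposed.
\end{proof}

\section{Hilbert space compression}\label{compression}

The number of exposed fibres is controlled by the shallow graph $\Theta_n$, while the number of fibres crossed in a long relator is controlled by the deep graph $B_n$. This gives the estimate we want.

\begin{prop}\label{linear}
For all $x,y\in G$ we have
\[
\frac{d(x,y)}{4A+2}\le\delta(x,y)\le d(x,y).
\]
\end{prop}

\begin{proof}
Let $\gamma$ be a geodesic from $x$ to $y$. If an edge of $\gamma$ lies in no long relator then, by Lemma \ref{twice}, its wall meets $\gamma$ in that edge alone. This wall separates $x$ from $y$.

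Let $R$ be a long relator and write $\sigma=\gamma\cap R$, $p=p(R)$ and $g=g(R)$. A ball of radius $5p$ in $R$ has at most $4^{5p+1}$ vertices, so $R$ has at most $4^{5p+3}$ exposed fibres. By \eqref{deep},
\[
4^{5p+3}\le\frac{g}{8A+4}\le\frac{|\sigma|}{4A+2}.
\]
Lemma \ref{cover} now shows that $\sigma$ crosses at least $|\sigma|/(4A+2)$ unexposed fibres an odd number of times. Let $\Phi$ be one of them and let $e\in\Phi$ be an edge of $\gamma$.

If $R'$ is another long relator then, by Lemma \ref{overlap}, neither of the segments $\sigma$ and $\gamma\cap R'$ contains the other. Any overlap between them therefore lies within $p$ of an endpoint of $\sigma$. Since $\Phi$ is not exposed, $R$ is the only long relator containing $e$. By Lemma \ref{twice}, the wall of $e$ meets $\gamma$ exactly in the edges of $\Phi$ on $\sigma$. There is an odd number of these, so the wall separates $x$ from $y$.

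The walls we have found meet $\gamma$ in pairwise disjoint non-empty sets, so they are distinct. There is one for each edge outside the long relators, and there are at least $|\gamma\cap R|/(4A+2)$ for each long relator $R$. Adding these contributions gives the lower bound. The upper bound was noted in section \ref{walls}.
\end{proof}

Let $f(x)$ be the characteristic function of the set of walls separating $x$ from the identity. For $1\le p<\infty$ we have $\|f(x)-f(y)\|_p^p=\delta(x,y)$, so
\begin{equation}\label{lp}
\left(\frac{d(x,y)}{4A+2}\right)^{1/p}\le\|f(x)-f(y)\|_p\le d(x,y)^{1/p}.
\end{equation}

\section{Exactness above and at the threshold}\label{exact}

We use the characterisation of exactness by uniform local amenability. Brodzki, Niblo, \v Spakula, Willett and Wright \cite{BNSWW} showed that property A implies this condition, and Elek \cite{El} proved the converse. For a set $E$ of vertices in a graph $L$, let $\partial_LE$ be the set of edges of $L$ with exactly one endpoint in $E$.

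\begin{thm*}[{\cite{BNSWW,El}}]
A finitely generated group is exact if and only if, for every finite generating set and every $\epsilon>0$, there is a number $N$ with the following property. Each non-empty finite induced subgraph $L$ of the Cayley graph contains a set $E$ with $1\le|E|\le N$ and $|\partial_LE|\le\epsilon|E|$.
\end{thm*}

\begin{proof}[Proof of Theorem A]
Proposition \ref{linear} and the cubulation of walls give the action, and \eqref{lp} gives the embedding in $\ell^1$.

The relators are finite induced $4$-regular subgraphs of $X$ of arbitrarily large girth. If a set $E$ of vertices in a relator $R$ has fewer than $\girth R$ elements then it spans a forest, so $|\partial_RE|\ge2|E|$. Hence $G$ is not exact (compare Willett \cite{Wi}).

The Hilbert space compression of $G$ is at least $1/2$ by \eqref{lp}, and at most $1/2$ by the theorem of Guentner and Kaminker.
\end{proof}

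For the rest of the paper $G$ is an arbitrary finitely generated group, with a Cayley graph of degree $D$ and word metric $d$. For a real function $\psi$ on a finite induced subgraph $L$, put
\[
\mathcal E(\psi)=\sum_{xy}(\psi(x)-\psi(y))^2,
\]
where $\sum_{xy}$ denotes a sum over the unoriented edges of $L$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{cs}
\sum_{xy}|\psi(x)^2-\psi(y)^2|\le\sqrt{2D\,\mathcal E(\psi)}\,\|\psi\|_2 .
\end{equation}
We also use the co-area principle. If $h\ge0$ is non-zero and $\sum_{xy}|h(x)-h(y)|\le\epsilon\sum_xh(x)$, then some non-empty level set $E=\{h>t\}$ with $t\ge0$ satisfies $|\partial_LE|\le\epsilon|E|$.

By Lemma \ref{average}, Theorem B is a special case of the following.

\begin{prop}\label{entropy}
Suppose that $Y$ embeds in Hilbert space on average, and that there is a Lipschitz map $f:G\to Y$ of asymptotic compression greater than $1/2$. Then $G$ is exact.
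\end{prop}

\begin{proof}
Let $\ell$ be the Lipschitz constant of $f$. Choose $\alpha>1/2$ and $C_1$ so that
\[
d_Y(f(x),f(y))^2\ge d(x,y)^{2\alpha}-C_1\qquad\text{for all }x,y\in G,
\]
and choose $0<\theta<2\alpha-1$. Given $\epsilon>0$, put
\[
\eta=\frac{\epsilon^2}{32D},\qquad U(t)=\eta\bigl(1-(1+t)^{-\theta}\bigr).
\]
On $[0,\infty)$ the function $U$ is increasing and concave, with values in $[0,\eta)$.

Let $L$ be a non-empty finite induced subgraph. For a non-negative unit vector $\psi\in\ell^2(L)$, let $H(\psi)=-\sum_x\psi(x)^2\log\psi(x)^2$. By compactness we may choose $\psi$ to minimise
\[
\mathcal E(\psi)+U(H(\psi)).
\]
Comparison with the constant vector gives $\mathcal E(\psi)\le\eta$. Write $\mu=\psi^2$ and $H=H(\psi)$.

\textbf{Claim:} Every map $u$ from $L$ to a Hilbert space satisfies
\begin{equation}\label{poincare}
U'(H)\sum_{x,y\in L}\mu(x)\mu(y)\|u(x)-u(y)\|^2\le\sum_{xy}\psi(x)\psi(y)\|u(x)-u(y)\|^2 .
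\end{equation}

We argue as in the usual derivation of a Poincar\'e inequality from a logarithmic Sobolev inequality. Summing over coordinates and subtracting a constant, we may assume that $u$ is real and that $\sum_x\mu(x)u(x)=0$. For small $s$ the functions $\psi_\pm=\psi\sqrt{1\pm su}$ are non-negative unit vectors, and Taylor expansion gives
\begin{align*}
\tfrac12\bigl(\mathcal E(\psi_+)+\mathcal E(\psi_-)\bigr)&=\mathcal E(\psi)+\frac{s^2}4\sum_{xy}\psi(x)\psi(y)(u(x)-u(y))^2+O(s^3),\\
\tfrac12\bigl(H(\psi_+)+H(\psi_-)\bigr)&=H-\frac{s^2}2\sum_x\mu(x)u(x)^2+O(s^3).
\end{align*}
By concavity, $U(H(\psi_\pm))\le U(H)+U'(H)(H(\psi_\pm)-H)$. The minimality of $\psi$ therefore forces
\[
2U'(H)\sum_x\mu(x)u(x)^2\le\sum_{xy}\psi(x)\psi(y)(u(x)-u(y))^2,
\]
which is \eqref{poincare}.

\textbf{Claim:} $H$ is bounded by a constant $H_0$ which does not depend on $L$.

Take $u=\phi\circ f$, where $\phi$ is the $1$-Lipschitz map provided for the measure $f_*\mu$ on $f(L)$. Since $\sum_{xy}\psi(x)\psi(y)\le D/2$, the right hand side of \eqref{poincare} is at most $\ell^2D/2$. Put $m=\sum_{x,y}\mu(x)\mu(y)d(x,y)$. As $2\alpha>1$, Jensen's inequality gives
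\begin{equation}\label{mean}
\eta\theta\,(1+H)^{-1-\theta}\,(m^{2\alpha}-C_1)\le\kappa\ell^2D/2 .
\end{equation}
On the other hand, for each fixed $y$ the weights $w(x)=\frac12(2D)^{-d(x,y)}$ have sum at most $1$. So $H\le-\sum_x\mu(x)\log w(x)$, and averaging over $y$ with respect to $\mu$ gives
\[
H\le\log2+m\log(2D).
\]
Together with \eqref{mean} this yields $m^{2\alpha}\le C_1+C_2(1+m)^{1+\theta}$, with $C_2$ independent of $L$. Since $1+\theta<2\alpha$, both $m$ and $H$ are bounded as claimed.

Now put $\tau=e^{-2H_0-1}$. The points with $\mu(x)<\tau$ have total mass at most $H_0/(2H_0+1)<1/2$. So the function $h=\max\{\mu-\tau/2,0\}$ has sum at least $1/4$, and its support has at most $2/\tau$ points. By \eqref{cs},
\[
\sum_{xy}|h(x)-h(y)|\le\sqrt{2D\eta}=\epsilon/4 .
\]
Some non-empty level set $E$ of $h$ therefore satisfies $|\partial_LE|\le\epsilon|E|$ and $|E|\le2/\tau$. The generating set was arbitrary, so $G$ is exact.
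\end{proof}

It remains to treat $L^p$. A metric space $Y$ has \emph{Markov type} $q$ if there is a constant $M$ such that
\[
\mathbb E\,d_Y(f(Z_t),f(Z_0))^q\le M\,t\;\mathbb E\,d_Y(f(Z_1),f(Z_0))^q
\]
for every stationary reversible Markov chain $(Z_t)$ on a finite set, every map $f$ from that set to $Y$, and every integer $t\ge1$. The space $L^p$ has Markov type $\min\{p,2\}$ \cite{Ba,NPSS}. Markov type was used to obstruct embeddings of graphs of large girth in \cite{LMN}, and of amenable groups in \cite{ANP}. Elek's theorem lets us apply the same idea to every non-exact group.

\begin{lemma}\label{markov}
If $G$ is not exact and $Y$ has Markov type $q$, then every Lipschitz map $f:G\to Y$ satisfies $\rho_f(r)=O(r^{1/q})$.
\end{lemma}

\begin{proof}
Fix a generating set and an $\epsilon\in(0,1)$ for which uniform local amenability fails. Given $t$, choose $L$ in which every non-empty set $E$ of at most $(D+1)^t$ vertices has $|\partial_LE|>\epsilon|E|$. By the co-area principle and \eqref{cs}, any $\psi$ supported on such a set satisfies $\mathcal E(\psi)\ge\epsilon^2\|\psi\|_2^2/(2D)$.

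Let $(Z_s)$ start from the uniform measure on $L$. At each step it crosses each incident edge of $L$ with probability $1/(2D)$, and otherwise stays where it is. Its transition matrix $P$ is symmetric, so the chain is stationary and reversible, and
\[
\langle P\psi,\psi\rangle=\|\psi\|_2^2-\mathcal E(\psi)/(2D)\ge0 .
\]
Up to time $t$ a walk from $x$ stays in the ball of radius $t$ about $x$ in $L$. The submatrix of $P$ indexed by this ball has norm at most $\beta=1-\epsilon^2/(4D^2)$. So, given $Z_0$, the law of $Z_t$ has $\ell^2$ norm at most $\beta^t$, and
\[
\mathbb P\bigl(d(Z_0,Z_t)\le ct\bigr)\le(D+1)^{ct/2}\beta^t .
\]
For a small $c>0$ depending only on $D$ and $\epsilon$, this is at most $1/2$ for all large $t$. If $\ell$ is the Lipschitz constant of $f$, the Markov type inequality gives $\frac12\rho_f(ct)^q\le Mt\ell^q$ for all large $t$. Since $\rho_f$ is non-decreasing, the lemma follows.
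\end{proof}

\begin{proof}[Proof of Theorem C]
If $\rho(r)/r^{1/q}$ is unbounded then (1) follows from Lemma \ref{markov}.

If it is bounded, consider the group of Theorem A and the map \eqref{lp} into $\ell^q$. A suitable scalar multiple of this map has compression function at least $\rho$. Both $\ell^p$ and $\ell^2$ embed isometrically in $L^p$, so (1) fails.
\end{proof}

\end{document}
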